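\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\stconn}{\mathsf{STCONN}}
\newcommand{\TP}{\mathrm{TP}_2}
\newcommand{\tz}{\tilde z}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Counting Planar Paths Beyond the Space-Time Frontier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that paths in planar acyclic graphs can be approximately counted by a deterministic algorithm that runs in polynomial time and uses $\bigO(n^\eps)$ space, for every constant $\eps>0$. The edges may carry arbitrary nonnegative weights, and the relative error may be any inverse polynomial. For weighted path sums in an $n\times n$ grid, even a planar one, the best polynomial-time bound we are aware of was $n/2^{\Theta(\sqrt{\log n})}$ space, due to Chmel, Dudeja, Kouck\'y, Mertz, and Rajgopal.

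First, we approximate every entry of an iterated product of totally positive matrices of order two within these bounds. The algorithm confines the computation between paths of conditional medians, and replaces everything outside by a few stored values. Second, we reduce arbitrary planar acyclic graphs to such products.

As a result we can evaluate soft dynamic time warping, and approximately count and sample optimal alignments, in the same time and space. Exact edit distance, longest common subsequence, and shortest paths in planar acyclic graphs are limiting cases. Removing planarity, nonnegativity, or approximation from our main theorem would give an $n^\eps$-space polynomial-time algorithm for general directed connectivity, which remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Space-Time Frontier}

How little memory does a polynomial-time algorithm need in order to find, or to count, the paths in a directed graph? For deciding $s$--$t$ connectivity ($\stconn$) on $n$ vertices, the record is the $n/2^{\Theta(\sqrt{\log n})}$ bound of Barnes, Buss, Ruzzo, and Schieber~\cite{BBRS98}. Kiyomi, Horiyama, and Otachi~\cite{KHO21} reached the same bound for the edit distance and the longest common subsequence of two strings of length $n$.

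Chmel, Dudeja, Kouck\'y, Mertz, and Rajgopal~\cite{CDKMR26} recently showed that all but $\bigO(\log n)$ bits of this memory can be \emph{catalytic} in the sense of~\cite{BCKLS14}, that is, borrowed while full and restored afterwards. They build on Cook and Pyne~\cite{CP26}; see~\cite{Ede26,CDS26} for related tradeoffs and for weighted distances. All of their results on sequences go through one counting problem. Given a weighted $n\times n$ grid, they compute the sum, over all paths between two vertices, of the product of the edge weights. They ask whether the $n/2^{\Theta(\sqrt{\log n})}$ barrier can be passed for the problems they study.

\subsection{Path Sums in Planar Graphs}

The grids of~\cite{CDKMR26} may have crossing diagonals, and their path sums are as hard as $\stconn$. The grids that arise from sequences, however, are planar and have nonnegative weights. Path sums in such graphs are of interest in their own right. They give the number of alignments of a prescribed kind, the likelihood in stochastic edit distance~\cite{RY98}, and the value of soft dynamic time warping~\cite{CB17}.

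Planarity is known to help with \emph{deciding} connectivity in polynomial time. Space $\tilde\bigO(\sqrt n)$ suffices for planar graphs on $n$ vertices~\cite{INPVW13,AKNW14}, space $\bigO(n^{1/4+\eps})$ for grid graphs~\cite{JT19}, and space $\bigO(n^\eps)$ for layered planar graphs~\cite{CT17}. Planar shortest paths can be found in space $\bigO(n^{1/2+\eps})$~\cite{CT15}. These algorithms look for a single path and may discard the others.

For \emph{counting} the known results point the other way, since exact path counting in planar acyclic graphs is as hard as in general ones~\cite{DKLM10}. We know of no earlier polynomial-time algorithm that uses planarity to approximate the path sum of an $n\times n$ grid in less space than~\cite{CDKMR26}. Sampling does not help directly, because a random walk may reach the target with exponentially small probability.

\subsection{Our Results}

For a directed acyclic graph (DAG) with edge weights $\mu$, let
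\[
Z(s,t)=\sum_{P\colon s\leadsto t}\ \prod_{e\in P}\mu(e).
\]
In the theorems below $n$ is the length of the input. Weights are rationals written in binary, and the accuracy parameter $q$ is written in unary.

\begin{theorem}[\textbf{Approximate counting in planar DAGs}]\label{thm:planar}
For every constant $\eps>0$ there is a deterministic algorithm with the following guarantee. Given a planar DAG with nonnegative weights, vertices $s,t$, and $q$, it outputs $\tilde Z$ with
\[
|\tilde Z-Z(s,t)|\le Z(s,t)/q ,
\]
using polynomial time and $\bigO(n^\eps)$ space.
\end{theorem}

The graph need not be layered or drawn on a grid, and $s$ and $t$ need not share a face. The theorem rests on a result about matrices. A nonnegative matrix is \emph{totally positive of order two} ($\TP$) if all its $2\times2$ minors are nonnegative~\cite{Kar68}. Such matrices may be dense.

\begin{theorem}[\textbf{Iterated products of $\TP$ matrices}]\label{thm:tp}
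For every constant $\eps>0$ there is a deterministic algorithm that, given $\TP$ matrices $A_1,\dots,A_L$ and $q$, approximates every entry of $A_1\cdots A_L$ within relative error $1/q$, using polynomial time and $\bigO(n^\eps)$ space.
\end{theorem}

When the weights are far apart, the sum is dominated by the optimal paths. This gives the following consequence.

\begin{theorem}[\textbf{Optimal paths and alignments}]\label{thm:opt}
For every constant $\eps>0$, the following can be computed deterministically in polynomial time and $\bigO(n^\eps)$ space.
\begin{enumerate}
\item In a planar DAG with integer costs written in unary: the exact minimum cost of an $s$--$t$ path, and the number of paths of this cost within relative error $1/q$.
\item For two strings: their exact edit distance and longest common subsequence length, and the number of optimal alignments within relative error $1/q$.
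\item For two point sequences with integer distances written in unary: their exact dynamic time warping and discrete Fr\'echet distances.
\end{enumerate}
\end{theorem}

These results pass the barrier for edit distance, for longest common subsequence, and for the counting problem behind them. They have three limitations. We do not improve the bound for $\stconn$ in general graphs. Our memory is ordinary and not catalytic. The degree of the polynomial running time grows quickly as $\eps$ decreases. In Appendix~\ref{app:sharp} we recall why the hypotheses of Theorem~\ref{thm:planar} cannot be dropped without a breakthrough for general $\stconn$.

\subsection{Proof Overview}

\subsubsection{Previous algorithms}

Consider a layered graph of width $w$. The algorithms of~\cite{BBRS98,KHO21,CDKMR26} cut each layer into $C$ classes and recurse on a middle layer, one class at a time. This saves a factor $C$ in space and loses a factor of at least $C$ in time at each level of the recursion. Polynomial time therefore limits $C$ to $2^{\bigO(\sqrt{\log n})}$.

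Let $K$ be a small power of $n$. Our plan is to multiply $K$ layers at once, in polynomial time and in space $K^{\bigO(1)}$. A constant number of such rounds handles any polynomial number of layers. The difficulty is that a single layer, with its $w$ values, does not fit in memory.

\subsubsection{Our approach for matrix products}

\paragraph{Median paths.}
Let $z_i=xA_1\cdots A_i$ be the vector of path sums on layer $i$. For shortest paths there is a classical way to divide a planar problem, used for instance in~\cite{AALM90}. Optimal paths from one source do not cross, so the path to a vertex is trapped between the paths to two vertices on either side of it. A path \emph{sum} cannot be trapped in this way, as every vertex of the previous layer may contribute to it.

We use medians in place of optimal predecessors. The terms of $z_i(v)=\sum_u z_{i-1}(u)A_i(u,v)$ define a distribution on $u$, and its median is a monotone function of $v$. Following medians backwards gives non-crossing paths. We select $\bigO(K)$ of them so that each vertex of layer $i$ lies in a region between two selected paths, and each region contains only about a $1/K$ fraction of the graph.

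\paragraph{Replacing the outside of a region.}
Most of the weight may come from paths that leave the region, so the outside cannot be ignored. The main observation is that it can be compressed. Beyond the median of a boundary vertex, the distribution of \emph{every} vertex in the region is a bounded, monotone reweighting of the distribution of that boundary vertex. Hence a few quantiles of the latter integrate the outside correctly for the whole region at once (Lemma~\ref{lem:tails}). We store these quantiles together with their weights. The region then becomes a much smaller instance of the same problem, and we solve it recursively whenever a value is requested. Rounding to quantiles is familiar from deterministic counting for monotone branching programs~\cite{GKMSVV11}. There it shrinks the width of the whole program, whereas we apply it only to the tails and keep the interior intact.

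We build such a summary for one layer after another. Building a summary consults the earlier ones, but reading a finished summary does not. This is why the depth of the recursion is constant and does not grow with the number of layers.

\paragraph{Recovering the precision.}
A summary of size $K^{\bigO(1)}$ has error $K^{-\bigO(1)}$, which is too large to be fed back into the recursion. We therefore use the rough values only to rescale the matrices. After rescaling, the desired value becomes the survival probability of a random walk, and this probability is at least $1/4$. Nisan's algorithm~\cite{Nis94} estimates it to any inverse polynomial accuracy. Turning rough counts into accurate ones through a random walk goes back to Sinclair and Jerrum~\cite{SJ89}.

\subsubsection{From planar DAGs to matrices}

Once the vertices on no $s$--$t$ path are deleted, the graph has one source and one sink. We unroll it so that they share a face, following an idea of~\cite{ABCDR09}, and a sweep of a visibility representation then yields $\TP$ matrices. Both the deletion and the sweep need reachability in planar DAGs, and the known bounds for it are too weak. We obtain the bound we need by repeatedly dividing the number of sources by $\Omega(K)$, until a theorem of Stolee and Vinodchandran~\cite{SV12} applies.

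\subsection{Future Work}

Three questions remain for planar counting. Can the space be made catalytic, with only $\bigO(\log n)$ free bits? Can it be made polylogarithmic? Does Theorem~\ref{thm:planar} extend to graphs with cycles, and thus to hitting probabilities in planar Markov chains? For general graphs the barrier of~\cite{BBRS98} still stands.

\section{Preliminaries}

\subsection{Machine Model}

Our machines have a read-only input and a write-only output, and only the work tapes count as space. Every algorithm receives a parameter $K$, which we assume exceeds a sufficiently large absolute constant.

\begin{definition}[Frugal algorithm]
A deterministic algorithm is \emph{frugal} if, for every constant $d$ and every input of length at most $K^d$, it uses time $K^{\bigO_d(1)}$ and space $\bigO_d(K^7)$.
\end{definition}

The exponent in the space bound does not depend on $d$. Taking $K=\Theta(n^{\eps/7})$, a frugal algorithm runs in polynomial time and $\bigO(n^\eps)$ space. Logspace algorithms are frugal.

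We use the usual composition of space-bounded algorithms. Intermediate results are never written down; each bit is recomputed when it is read. Under composition, space bounds add and time bounds multiply. Thus $\bigO_d(1)$ nested frugal algorithms form a frugal algorithm, and so do polynomially many consecutive calls between which $\bigO_d(K^7)$ bits are kept. When we say that data is \emph{stored}, we mean that it is actually written on the work tape.

\subsection{Matrices and Arithmetic}

Vectors are row vectors unless stated otherwise, and inequalities between vectors are entrywise. We write $[a,b]$ for an interval of integers. A vector or matrix is \emph{positive} if all its entries are.

\begin{definition}[$\TP$ matrix]
A nonnegative, possibly rectangular, matrix $A$ is $\TP$ if
\[
A(u,v)A(u',v')\ge A(u,v')A(u',v)\qquad\text{whenever } u<u' \text{ and } v<v'.
\]
\end{definition}

Submatrices of $\TP$ matrices are $\TP$, and by the Cauchy--Binet formula so are products. For positive $A$, the condition says that $A(u,v')/A(u,v)$ is nondecreasing in $u$ whenever $v\le v'$.

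\begin{proposition}[\cite{HAB02}]\label{prop:arith}
Iterated sums and products, quotients, floors, and comparisons of rationals written in binary can be computed in logarithmic space.
\end{proposition}

All arithmetic is therefore exact unless we round explicitly. To \emph{round} a positive rational of bit length $N$ with relative error $\eta$ is to replace it by a number $a2^b$, for integers $a,b$ with $\bigO(\log(N/\eta))$ bits. Rounded numbers are short enough to store.

Nisan's simulation of randomized logspace estimates acceptance probabilities to inverse polynomial accuracy. We use it in the following form.

\begin{proposition}[\cite{Nis94}; see also~\cite{CCM06}]\label{prop:nisan}
Let $B_1,\dots,B_k$ be nonnegative rational matrices with row sums at most $1$, and let $q$ be given in unary. The row sums of $B_k\cdots B_1$ can be approximated deterministically within additive error $1/q$ in polynomial time and $\bigO(\log^2N)$ space, where $N$ is the input length.
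\end{proposition}

\subsection{Planar Graphs}

Undirected connectivity, spanning forests, and planar embeddings can be computed in logarithmic space~\cite{Rei08,AM04}. We need three further results.

\begin{proposition}[\cite{LT80}]\label{prop:lt}
Every planar graph on $M$ vertices has a set of $\bigO(\sqrt{MK})$ vertices whose removal leaves components of at most $M/K$ vertices. Such a set can be found in time $\bigO(M\log M)$.
\end{proposition}

\begin{proposition}[\cite{SV12}]\label{prop:sv}
Reachability in an embedded planar DAG with $m$ sources reduces in logarithmic space to reachability in a directed graph with $\bigO(m)$ vertices.
\end{proposition}

A \emph{planar $st$-graph} is an embedded planar DAG with one source and one sink, both on the outer face. Its \emph{dual} has a vertex for each face, where the outer face is split into a left and a right part. For each edge $e$, the dual has an edge from the face $\mathrm{left}(e)$ on its left to the face on its right. A \emph{topological numbering} of a DAG is a bijection from its vertices to $1,2,\dots$ that increases along edges.

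\begin{proposition}[\cite{RT86,TT86}; see~\cite{DETT99}, Chapter 4]\label{prop:vis}
The dual of a planar $st$-graph is a planar DAG. Let $Y$ and $X$ be topological numberings of the graph and of its dual. Draw each edge $e=(u,v)$ as the vertical segment with abscissa $X(\mathrm{left}(e))$ between heights $Y(u)$ and $Y(v)$. Draw each vertex $v$ as the horizontal segment at height $Y(v)$ that spans its incident edges. Then the edge segments have disjoint interiors, and each edge segment meets only the segments of its two endpoints.
\end{proposition}

\section{Medians and Tails}

In this section we study a single layer. Let $A$ be a positive $\TP$ matrix with rows indexed by $1,2,\dots$, let $f$ be a positive vector, and let $S=fA$.

\begin{definition}[Median map]
The \emph{median map} $\pi$ of $(f,A)$ sends a column $v$ to the least row $u$ such that
\[
\sum_{u'\le u}f(u')A(u',v)\ge S(v)/2 .
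\]
\end{definition}

The rows $u\le\pi(v)$ contribute at least half of $S(v)$, and so do the rows $u\ge\pi(v)$.

\begin{lemma}\label{lem:mono}
The median map is nondecreasing.
\end{lemma}

\begin{proof}
Let $v<v'$. The terms of $S(v')$ arise from the terms of $S(v)$ by multiplying the term of row $u$ by $A(u,v')/A(u,v)$, which is nondecreasing in $u$. So the share of any initial segment of rows in $S(v')$ is at most its share in $S(v)$.
\end{proof}

The next lemma is the core of the algorithm. One sparse vector accounts for both tails, simultaneously for a whole interval of columns.

\begin{lemma}[Compressing the tails]\label{lem:tails}
Let $\alpha\le\beta$ be columns, let $I=[\pi(\alpha),\pi(\beta)]$, and let $0<\delta\le 1$. There is a nonnegative vector $\omega$ with at most $8/\delta$ nonzero entries, all rounded, such that for every $v\in[\alpha,\beta]$,
\[
\Bigl|(\omega A)(v)-\sum_{u\notin I}f(u)A(u,v)\Bigr|\le\delta S(v).
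\]
Given $f,A,\alpha,\beta$, and the integer $1/\delta$ in unary, $\omega$ can be computed in logarithmic space.
\end{lemma}

\begin{proof}
We begin with the left tail $[1,a]$, where $a=\pi(\alpha)-1$; if $a=0$ there is nothing to do. Put
\[
\nu(u)=f(u)A(u,\alpha),\qquad F(u)=\sum_{u'\le u}\nu(u'),\qquad \theta=\delta S(\alpha)/8 .
\]
Let $F'(u)=\theta\lfloor F(u)/\theta\rfloor$. For $u\in[1,a]$ define
\[
\nu'(u)=F'(u)-F'(u-1),\qquad \omega(u)=\nu'(u)/A(u,\alpha).
\]
Each nonzero $\nu'(u)$ is at least $\theta$, and these values sum to at most $F(a)<S(\alpha)/2$. So there are at most $4/\delta$ of them. None of this depends on $v$.

Now fix $v\in[\alpha,\beta]$ and let $g(u)=A(u,v)/A(u,\alpha)$, with $g(0)=0$. This function is nondecreasing. Therefore
\begin{equation}\label{eq:dom}
S(v)\ge\sum_{u\ge\pi(\alpha)}\nu(u)g(u)\ge g(a)\,S(\alpha)/2 .
\end{equation}
Write $E=F-F'$, so that $0\le E<\theta$. Summation by parts gives
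\[
\sum_{u\le a}\bigl(f(u)-\omega(u)\bigr)A(u,v)=\sum_{u\le a}g(u)\bigl(\nu(u)-\nu'(u)\bigr)
=\sum_{u\le a}\bigl(g(u)-g(u-1)\bigr)\bigl(E(a)-E(u-1)\bigr).
\]
The increments of $g$ are nonnegative and sum to $g(a)$. So the absolute value of this expression is at most $\theta g(a)$, which is at most $\delta S(v)/4$ by~\eqref{eq:dom}.

The right tail $\{u>\pi(\beta)\}$ is symmetric. We reverse the order of the rows and use $\beta$ in place of $\alpha$. The ratio $A(u,v)/A(u,\beta)$ is nondecreasing in the reversed order, and the rows $u\le\pi(\beta)$ contribute at least half of $S(\beta)$. This adds at most $4/\delta$ nonzero entries and an error of at most $\delta S(v)/4$. We set $\omega=0$ on $I$.

At this point the error is at most $\delta S(v)/2$, and in particular $(\omega A)(v)\le2S(v)$. Rounding the entries of $\omega$ with relative error $\delta/4$ adds at most $\delta S(v)/2$. The space bound follows from Proposition~\ref{prop:arith}.
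\end{proof}

\section{Products of Totally Positive Matrices}

We now prove Theorem~\ref{thm:tp}, first for at most $K$ positive matrices and then in general.

\subsection{Short Products via Thin Regions}

A \emph{short instance} consists of a positive vector $x$ of length $w_0$, positive $\TP$ matrices $A_1,\dots,A_k$ with $0\le k\le K$, and $q$ in unary. The matrix $A_i$ has size $w_{i-1}\times w_i$. We call $[1,w_i]$ the $i$-th \emph{layer} and $W=w_0+\dots+w_k$ the \emph{volume}. Let $z_0=x$ and $z_i=z_{i-1}A_i$.

\begin{lemma}\label{lem:short}
There is a frugal algorithm that, given a short instance, approximates every entry of $z_k$ within relative error $1/q$.
\end{lemma}

\begin{proof}
We show by induction on $r$ that the algorithm below is correct and frugal on instances of volume $W\le K^{r/2}$, with constants that may depend on $r$. The volume is at most the input length, so $r=2d$ covers all inputs of length at most $K^d$.

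If $W\le K^{5/2}$, we compute the vectors $z_i$ in turn, rounding each with relative error $1/(4qK)$ and storing it. From now on assume $W>K^{5/2}$, and set
\[
\delta=\frac1{32K^3},\qquad \eta_i=4Ki\delta\le\frac1{8K}\quad(0\le i\le k).
\]
For $i=1,\dots,k$ in turn we build and store a \emph{summary} $D_i$. It determines a vector $\tz_i$, which is not stored, and we maintain the invariant
\begin{equation}\label{eq:inv}
|\tz_i-z_i|\le\eta_i z_i .
\end{equation}
We start with $\tz_0=x$. By~\eqref{eq:inv}, all the vectors $\tz_i$ are positive.

\paragraph{Building a summary.}
Suppose that $D_1,\dots,D_{i-1}$ are stored. For $1\le j\le i$, let $\pi_j$ be the median map of $(\tz_{j-1},A_j)$. For $v$ in layer $i$, define its \emph{median path} by $p_i(v)=v$ and $p_{j-1}(v)=\pi_j(p_j(v))$, and let
\[
h(v)=\sum_{j=0}^{i}p_j(v)\in[1,W].
\]
By Lemma~\ref{lem:mono}, each $p_j$ is nondecreasing, and hence so is $h$. Group the vertices of layer $i$ by the value $\lceil Kh(v)/W\rceil$. There are at most $K$ groups, and each is an interval.

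Consider a group $[\alpha,\beta]$. Its \emph{region} is the sequence of intervals $J_j=[p_j(\alpha),p_j(\beta)]$ for $0\le j\le i$. The region is thin:
\begin{equation}\label{eq:thin}
\sum_{j=0}^i|J_j|=h(\beta)-h(\alpha)+i+1\le\frac WK+K+1\le\frac{2W}K\le\frac W{\sqrt K}.
\end{equation}
For $1\le j\le i$, apply Lemma~\ref{lem:tails} to $(\tz_{j-1},A_j)$ and the column interval $J_j$. The interval $I$ of that lemma is exactly $J_{j-1}$. Call the resulting sparse vector $\omega_j$. The summary $D_i$ lists, for every group, the endpoints of $J_0,\dots,J_i$ and the nonzero entries of $\omega_1,\dots,\omega_i$.

\paragraph{Reading a summary.}
Fix a group. Let $A_j^J$ be the submatrix of $A_j$ with rows $J_{j-1}$ and columns $J_j$. Let $b_0$ be the restriction of $x$ to $J_0$, and for $j\ge1$ let $b_j$ be the restriction of $\omega_jA_j$ to $J_j$. Define vectors $y_j$ on $J_j$ by
\[
y_0=b_0,\qquad y_j=y_{j-1}A^J_j+b_j .
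\]
Unrolling the recurrence gives
\[
y_i=\sum_{j=0}^i b_jA^J_{j+1}\cdots A^J_i .
\]
Since $A_j$ is positive, each $b_j$ is either zero or positive. Each nonzero summand is thus a short instance, and by~\eqref{eq:thin} its volume is at most $K^{(r-1)/2}$. We solve these instances recursively with relative error $\delta$, and define $\tz_i$ on $J_i=[\alpha,\beta]$ to be the sum of the answers. Then $|\tz_i-y_i|\le\delta y_i$ on $J_i$. The recursive calls are deterministic, so $\tz_i$ is a fixed vector that depends only on $D_i$ and the input.

\paragraph{The invariant.}
Write $\eta=\eta_{i-1}$, so that $|\tz_j-z_j|\le\eta z_j$ for all $j<i$. We claim that
\begin{equation}\label{eq:region}
|y_j-z_j|\le(\eta+2j\delta)z_j\quad\text{on }J_j,\qquad 0\le j\le i .
\end{equation}
For $j=0$ the left side is zero. Let $j\ge1$ and $v\in J_j$. Split $z_j(v)=z^{\rm in}+z^{\rm out}$, where the two parts are the sums of $z_{j-1}(u)A_j(u,v)$ over $u\in J_{j-1}$ and over $u\notin J_{j-1}$. By induction on $j$,
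\[
\bigl|(y_{j-1}A_j^J)(v)-z^{\rm in}\bigr|\le\bigl(\eta+2(j-1)\delta\bigr)z^{\rm in}.
\]
Next, $\tz_{j-1}A_j\le2z_j$, so Lemma~\ref{lem:tails} and the bound on $\tz_{j-1}$ give
\[
\bigl|b_j(v)-z^{\rm out}\bigr|\le\eta\, z^{\rm out}+2\delta z_j(v).
\]
Adding the two inequalities proves~\eqref{eq:region}. In particular $y_i\le2z_i$, and hence
\[
|\tz_i-z_i|\le(\eta+2K\delta+2\delta)z_i\le\eta_iz_i .
\]
This is~\eqref{eq:inv}.

\paragraph{Recovering the precision.}
Once all summaries are stored, define $w_i\times w_{i-1}$ matrices
\[
B_i(v,u)=\frac{\tz_{i-1}(u)A_i(u,v)}{(1+1/K)\,\tz_i(v)} .
\]
By~\eqref{eq:inv}, each row sum is at most
\[
\frac{1+1/(8K)}{(1+1/K)(1-1/(8K))}\le1 .
\]
In the product $B_k\cdots B_1$ the intermediate values $\tz_i$ cancel, and $\tz_0=x$. So the sum of row $v$ of this product is exactly
\[
\rho(v)=\frac{z_k(v)}{(1+1/K)^k\,\tz_k(v)}\ge\frac1{e\cdot 9/8}\ge\frac14 .
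\]
We use Proposition~\ref{prop:nisan} to estimate $\rho(v)$ within additive error $1/(4q)$, which is a relative error of at most $1/q$. Multiplying the estimate by $(1+1/K)^k\tz_k(v)$ gives the output.

\paragraph{Time and space.}
There are at most $K$ summaries. Each has at most $K$ groups, each group has at most $K$ sparse vectors, and each such vector has $\bigO(K^3)$ nonzero entries. All summaries together take $\bigO(K^6\log K)$ bits.

Given the stored summaries $D_1,\dots,D_{i-1}$, the list $(\tz_0,\dots,\tz_{i-1})$ is computed by polynomially many separate recursive calls. The instance of each call has polynomial length and is a logspace function of the input and one summary. The new summary $D_i$ is a logspace function of the input and this list. Computing $D_i$ therefore nests only a constant number of frugal algorithms, whatever the value of $i$, and we do it at most $K$ times in succession. The last step applies Proposition~\ref{prop:nisan} to a logspace function of the input and $(\tz_0,\dots,\tz_k)$. So the algorithm is frugal.
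\end{proof}

\subsection{Long Products}

An approximation of a $\TP$ matrix need not be $\TP$, so we repair it before using it again.

\begin{lemma}\label{lem:repair}
Let $C$ be a positive $\TP$ matrix with at most $w$ rows and at most $w$ columns. Suppose that $|\tilde C-C|\le\gamma C$ entrywise, where $\gamma\le1/8$. Then
\[
C'(u,v)=\tilde C(u,v)(1+8\gamma)^{uv}
\]
is a positive $\TP$ matrix, and $e^{-9\gamma w^2}C\le C'\le e^{9\gamma w^2}C$.
\end{lemma}

\begin{proof}
For $u<u'$ and $v<v'$,
\[
\frac{C'(u,v)C'(u',v')}{C'(u,v')C'(u',v)}\ge\Bigl(\frac{1-\gamma}{1+\gamma}\Bigr)^2(1+8\gamma)^{(u'-u)(v'-v)}\ge1,
\]
because $\bigl(\frac{1+\gamma}{1-\gamma}\bigr)^2=1+\frac{4\gamma}{(1-\gamma)^2}\le1+8\gamma$. Also $1-\gamma\le C'(u,v)/C(u,v)\le e^{\gamma+8\gamma w^2}$.
\end{proof}

\begin{lemma}\label{lem:long}
There is a frugal algorithm that, given $\TP$ matrices $A_1,\dots,A_L$ and $q$, approximates every entry of $A_1\cdots A_L$ within relative error $1/q$.
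\end{lemma}

\begin{proof}
Let $w$ be the largest dimension. Suppose first that the matrices are positive, and set $\gamma=1/(18qw^2L)$. In one round, we divide the current sequence into blocks of $K$ consecutive matrices, where the last block may be shorter. A block with a single matrix is left as it is. For every other block we approximate its product within relative error $\gamma$. This is done row by row using Lemma~\ref{lem:short}, with a row of the first matrix as $x$. We then replace the block by the repaired matrix of Lemma~\ref{lem:repair}.

Each round is frugal and outputs positive $\TP$ matrices. On inputs of length at most $K^d$, one matrix remains after at most $d$ rounds. Every replacement shortens the sequence, so there are fewer than $L$ replacements in total. Each changes every entry of the overall product by a factor within $e^{\pm9\gamma w^2}$. The total factor is within $e^{\pm1/(2q)}$, and this is within $1\pm1/q$.

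Now allow zero entries. After clearing denominators, we may assume that the entries are integers in $[0,M]$. If some $A_i$ is the zero matrix, the product is zero. Otherwise put $\xi=1/(8qw^{3L}M^L)$, and let $G(u,v)=\xi^{|u-v|}$ denote a square matrix of whatever size is required. It is $\TP$, since $|u-v|+|u'-v'|\le|u-v'|+|u'-v|$ for $u<u'$ and $v<v'$. So $A_i'=GA_iG$ is positive and $\TP$.

Let $P$ be an entry of $A_1\cdots A_L$, and let $P'$ be the same entry of $A'_1\cdots A'_L$. Then $P'$ is a sum of at most $w^{3L}$ terms. The terms that use only diagonal entries of $G$ add up to $P$, and each other term is at most $\xi M^L$. Thus $P\le P'\le P+1/(8q)$. We approximate $P'$ within relative error $1/(4q)$. If $P=0$, the result is below $1/2$, and we output $0$. Otherwise $P\ge1$, and the result is at least $3/4$ and within relative error $1/q$ of $P$.
\end{proof}

Theorem~\ref{thm:tp} follows by taking $K=\Theta(n^{\eps/7})$.

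\section{Planar DAGs via Graph Decomposition}

In this section we prove Theorem~\ref{thm:planar}.

\subsection{Reachability via Fewer Sources}

We need a separator that removes only an $\bigO(1/K)$ fraction of the vertices. This is much weaker than the bound of Lipton and Tarjan, and it can be found in a contracted graph that is small enough to store.

\begin{lemma}\label{lem:sep}
There is a frugal algorithm that, given a simple undirected planar graph $H$ with $m\ge K^3$ vertices, finds a set $S$ of $\bigO(m/K)$ vertices such that each component of $H-S$ has $\bigO(m/K)$ vertices. The constants in these two bounds are absolute.
\end{lemma}

\begin{proof}
Embed $H$. Replace each non-isolated vertex by a path with one vertex for each incident edge, in the order of the embedding. The resulting graph $H_1$ is planar, has maximum degree at most $3$, and has at most $7m$ vertices. Let $b=\lceil7m/K^3\rceil$, and note that $b\le8m/K^3$. Take a spanning forest of $H_1$, and set aside the components with at most $b$ vertices.

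A tree with $N\ge2$ vertices and maximum degree at most $3$ has an edge with at least $(N-1)/3$ vertices on each side, namely the edge from a centroid to its largest branch. As long as some remaining tree has more than $b$ vertices, we find such an edge, store it, and delete it. The final trees, which we call \emph{clusters}, have between $b/3$ and $b$ vertices each. So their number is $M\le3K^3$, and we store fewer than $M$ edges.

Contracting the clusters gives a planar graph on $M$ vertices. We store it and apply Proposition~\ref{prop:lt}, which removes $\bigO(K^2)$ clusters. Let $S$ be the set of vertices of $H$ whose path meets a removed cluster. Then $|S|=\bigO(K^2b)=\bigO(m/K)$. A component of $H-S$ corresponds to a connected subgraph of $H_1$ that avoids the removed clusters. It therefore has at most $\max(b,Mb/K)=\bigO(m/K)$ vertices.
\end{proof}

\begin{lemma}\label{lem:reach}
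There is a frugal algorithm that decides reachability in planar DAGs. Consequently, a topological numbering of a planar DAG can be computed frugally.
\end{lemma}

\begin{proof}
We show by induction on $r$ that the algorithm is frugal on DAGs with at most $K^{r/2}$ sources. As before, $r=2d$ covers all inputs of length at most $K^d$.

To decide whether $s$ reaches $t$, first delete the edges entering $s$. This makes $s$ a source and creates no other source. Call the resulting graph $G$, and let $m$ be its number of sources. If $m\le K^3+1$, we apply Proposition~\ref{prop:sv} and run breadth-first search on the $\bigO(K^3)$ vertices of the result.

Otherwise, let each vertex that is not a source select its first incoming edge. As $G$ is acyclic, the selected edges form $m$ disjoint trees rooted at the sources. Contract these trees, and forget directions, loops, and multiplicities, to obtain a planar graph $H$ on $m$ vertices. Take $S$ from Lemma~\ref{lem:sep} and add the tree of $s$ to it. For a set $B$ of trees, let $V_B$ be the set of vertices of $G$ in these trees.

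For each component $B$ of $H-S$, let $G_B$ be the subgraph of $G$ induced by $V_S\cup V_B$. It consists of whole trees, so its sources are among their roots, and there are $\bigO(m/K)$ of them. We \emph{keep} a vertex of $V_B$ if it is reachable in $G_B$ from some vertex of $V_S$. This is decided by recursive calls. Let $G'$ be the subgraph induced by $V_S$ and the kept vertices.

Every kept vertex has an in-neighbor in $G'$, namely its predecessor on the path that caused it to be kept. Every vertex of $V_S$ other than a root has its selected in-neighbor in $V_S$. Hence $G'$ has at most $|S|=\bigO(m/K)$ sources.

Moreover, $G'$ contains every vertex $v$ that is reachable from $s$ in $G$. Indeed, suppose that $v\in V_B$, and consider a path from $s$ to $v$. The path starts in $V_S$. After its last vertex in $V_S$ it stays in $V_B$, since no edge joins different components of $H-S$. So $v$ is kept. It follows that $s$ reaches $t$ in $G$ if and only if $t$ belongs to $G'$ and $s$ reaches $t$ in $G'$. We decide this by one more recursive call.

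All recursive calls are on planar DAGs with $\bigO(m/K)$ sources, which is at most $K^{(r-1)/2}$ because $K$ is large. Only two of them are nested, so the algorithm is frugal.

Finally, sorting the vertices by their number of ancestors, with ties broken by name, gives a topological numbering.
\end{proof}

\subsection{From Graphs to Matrices}

\begin{lemma}[Unrolling]\label{lem:unroll}
Let $G$ be a planar DAG with nonnegative weights, whose only source is $s$ and whose only sink is $t\ne s$. In logarithmic space we can construct a planar $st$-graph $\hat G$ with nonnegative weights and the same value $Z(s,t)$.
\end{lemma}

\begin{proof}
Subdivide every edge, giving the second half weight $1$. Let $N$ be the resulting number of vertices, and embed the graph in the sphere. Following first outgoing edges from $s$ gives a directed path $Q$ to $t$. Cutting the sphere along $Q$ yields a disk whose boundary consists of two copies of $Q$ that share $s$ and $t$.

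Place $2N+1$ copies of this disk side by side, indexed by $j\in[-N,N]$. Disk $j$ is bounded by copies $Q_j$ and $Q_{j+1}$ of $Q$, and consecutive disks are glued along their common copy. All disks share $s$ and $t$. The result is a plane graph $\hat G$ whose outer face is bounded by $Q_{-N}$ and $Q_{N+1}$. It is described directly by the rotation system of $G$.

The natural projection from $\hat G$ to $G$ preserves directed edges, so $\hat G$ is acyclic. Let $v\ne s,t$ be a vertex of $\hat G$. The projection maps the edges at $v$ injectively to the edges at its image. This map is a bijection unless $v$ lies on $Q_{-N}$ or $Q_{N+1}$, and in that case $v$ still has its two edges on that path. So $v$ is neither a source nor a sink, and $\hat G$ is a planar $st$-graph.

Give each edge the weight of its projection, with one exception. An edge leaving $s$ gets weight $0$ unless it lies on $Q_0$ or in the interior of disk $0$. Thus each edge leaving $s$ in $G$ has exactly one designated copy that retains its weight.

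Assign index $j$ to the inner vertices of $Q_j$ and to the vertices in the interior of disk $j$. The head of a designated edge has index $0$ or $1$, and each later edge not entering $t$ changes the index by at most one. An $s$--$t$ path in $G$ has at most $N-2$ inner vertices. It can therefore be lifted edge by edge, starting with the designated copy, without meeting an inner vertex of $Q_{-N}$ or $Q_{N+1}$. The lift is unique. Conversely, every $s$--$t$ path of $\hat G$ that begins with a designated edge is the lift of its projection. Lifting preserves weights, and all other paths have weight $0$.
\end{proof}

\begin{lemma}[Sweeping]\label{lem:sweep}
Given a planar $st$-graph with nonnegative weights, we can frugally compute $\TP$ matrices whose product is the $1\times1$ matrix $Z(s,t)$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:reach} to compute topological numberings of the graph and of its dual, and consider the drawing of Proposition~\ref{prop:vis}. Let $v_1=s,v_2,\dots,v_N=t$ be the vertices in order of height. For $1\le i<N$, let $C_i$ be the set of edges crossing height $i+1/2$, ordered by abscissa. These abscissas are distinct.

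Let $A_1$ be the row vector of weights of the edges in $C_1$, and let $A_N$ be the all-ones column vector indexed by $C_{N-1}$. For $1<i<N$, define $A_i$ with rows $C_{i-1}$ and columns $C_i$ by
\[
A_i(e,e')=\begin{cases}1&\text{if }e=e',\\ \mu(e')&\text{if $e$ enters $v_i$ and $e'$ leaves $v_i$},\\0&\text{otherwise.}\end{cases}
\]
By induction, the entry of $A_1\cdots A_i$ at $e\in C_i$ is the total weight of the paths from $s$ whose last edge is $e$. The set $C_{N-1}$ consists of the edges entering $t$, so $A_1\cdots A_N=Z(s,t)$.

The matrices $A_1$ and $A_N$ have no $2\times2$ minors. For $1<i<N$, each edge common to $C_{i-1}$ and $C_i$ passes either to the left or to the right of the segment of $v_i$. So $A_i$ is block diagonal, with blocks of size $1\times1$ and one rectangular block of rank at most one. Let $u<u'$ be rows and $v<v'$ be columns. If $A_i(u,v')A_i(u',v)>0$, then all four indices belong to one block, and the minor is zero. Otherwise the minor is clearly nonnegative. Hence $A_i$ is $\TP$.
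\end{proof}

\subsection{Final Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
If $s=t$, the answer is $1$. Otherwise use Lemma~\ref{lem:reach} to delete all vertices that lie on no $s$--$t$ path. If nothing remains, the answer is $0$. If something remains, $s$ is its only source and $t$ is its only sink. We apply Lemma~\ref{lem:unroll}, then Lemma~\ref{lem:sweep}, and then Lemma~\ref{lem:long}. This is a composition of four frugal algorithms, and we take $K=\Theta(n^{\eps/7})$.
\end{proof}

\section{Edit Distance, Alignments, and Sampling}

Encoding costs in the exponents of the weights is the device of~\cite{CDKMR26}. There the sum is computed exactly, but its leading bits are all that we need.

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
For the first item, assume that $q\ge2$ and that an $s$--$t$ path exists. Let $D$ be the minimum cost and let $R$ be the number of paths of cost $D$. There are at most $2^{|E|}$ paths in total. Give an edge of cost $c$ the weight $\xi^c$, where $\xi=2^{-|E|}/(8q)$. These weights have polynomial bit length, and
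\[
R\le Z(s,t)/\xi^D\le R+1/(8q).
\]
Compute $\tilde Z$ with relative error $1/(4q)$. Then $\tilde Z/\xi^D$ is within relative error $1/q$ of $R$, and so it lies between $1/2$ and $2^{|E|+1}$. Since $1/\xi>2^{|E|+2}$, only one integer $D$ has this property. We find it by trying all candidates, and output $D$ and $\tilde Z/\xi^D$.

For the second item, alignments of two strings are the corner-to-corner paths in the usual grid with edges $(i,j)\to(i+1,j)$, $(i,j)\to(i,j+1)$, and $(i,j)\to(i+1,j+1)$. This is a planar DAG. For edit distance, diagonals on matching symbols cost $0$ and all other edges cost $1$. For longest common subsequence, we keep only the diagonals on matching symbols and give them cost $-1$, while all other edges cost $0$.

For the third item we use the same grid on pairs of points. For dynamic time warping, each edge costs the distance of the pair at its head, and we add the distance of the first pair. The discrete Fr\'echet distance is the least threshold for which the corners are connected through pairs at distance at most that threshold. We try each of the given distances as the threshold.

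In all cases the graph is computable in logarithmic space and has polynomial size, which only changes $\eps$ by a constant factor.
\end{proof}

Soft dynamic time warping with temperature $T>0$ is $-T\ln\sum_P e^{-\mathrm{cost}(P)/T}$, where $P$ ranges over the paths of the same grid. Suppose that $T$ and the ratios of the distances to $T$ are polynomially bounded. Then Theorem~\ref{thm:planar}, applied to rational approximations of the weights, gives this value to any inverse polynomial additive error. We can also sample paths.

\begin{corollary}
In the setting of Theorem~\ref{thm:planar}, suppose that $Z(s,t)>0$. A randomized algorithm using polynomial time and $\bigO(n^\eps)$ space outputs an $s$--$t$ path whose distribution is within total variation distance $1/q$ of the distribution proportional to path weight.
\end{corollary}

\begin{proof}
The exact distribution is generated by starting at $s$ and leaving each vertex $u\ne t$ along an edge $(u,v)$ chosen with probability proportional to $\mu(u,v)Z(v,t)$. We use the estimates of Theorem~\ref{thm:planar} with relative error $1/(8qn)$, and $\bigO(\log n)$ random bits for each choice. Each of the at most $n$ steps is then within total variation distance $1/(qn)$ of the exact step. Only the current vertex is kept between steps.
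\end{proof}

With the weights used in the proof of Theorem~\ref{thm:opt}, this samples an almost uniform optimal alignment.

\appendix
\section{The Role of the Hypotheses}\label{app:sharp}

The reductions in this appendix are standard; compare~\cite{DKLM10,CDKMR26}. We include them to show where Theorem~\ref{thm:planar} meets the barrier for general graphs.

\begin{proposition}
Suppose that one of the following problems can be solved in polynomial time and $\bigO(n^\eps)$ space for every $\eps>0$. Then the same is true of $\stconn$.
\begin{enumerate}
\item Deciding whether $Z(s,t)\ne0$ in a layered grid with crossing diagonals and weights in $\{0,1\}$.
\item Deciding whether $Z(s,t)\ne0$ in a planar DAG with weights in $\{-1,1\}$.
\item Computing $Z(s,t)$ exactly in a planar DAG with nonnegative integer weights.
\end{enumerate}
\end{proposition}

\begin{proof}
We give logspace reductions from $\stconn$ on a loopless graph with $N$ vertices. As in~\cite{CP26}, keep a register $r_v$ for each vertex, with $r_s=1$ and all others $0$. Make $N$ passes over the edges, and add $r_u$ to $r_v$ for each edge $(u,v)$. At the end $0\le r_t\le2^{N^3}$, and $r_t\ne0$ exactly when $s$ reaches $t$.

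Place the registers in a line. Each addition can be performed by swaps of adjacent registers and one addition between adjacent registers. Drawing each of these operations as one layer of a grid gives an instance of the first problem with $Z(s,t)=r_t$. Only the swaps create crossings. They can be eliminated using
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}=
\begin{pmatrix}1&0\\1&1\end{pmatrix}
\begin{pmatrix}1&-1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}
\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
since each factor on the right is a layer without crossings. This gives an instance of the second problem. Finally, replacing each weight $-1$ by $2^{N^3}$ preserves $Z(s,t)$ modulo $2^{N^3}+1$, so a solution to the third problem determines $r_t$.
\end{proof}

\end{document}
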